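\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{conjecture}[proposition]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\di}{\mathrm d}
\newcommand{\bb}{\bar\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\Sh}{\mathcal E}
\newcommand{\en}{\mathsf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Coulomb's law in lattice gauge theory]{Coulomb's Law and the Continuum Limit of Wilson Loops in Four-Dimensional $U(1)$ Lattice Gauge Theory}
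\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that compact $U(1)$ lattice gauge theory in four dimensions, at any fixed and sufficiently weak coupling, homogenizes to Maxwell's theory at the level of Wilson loops. The result applies to the Wilson action, the Villain action and a general class of analytic actions. The logarithm of a Wilson loop expectation is shown to be a Coulomb energy, with a renormalized coupling, plus a quasi-local density along the loop. We deduce Coulomb's law for the static potential with an algebraic error, the convergence of renormalized Wilson loops, and the reciprocity of the effective electric and magnetic couplings. The proof is a self-contained renormalization argument, in a norm which controls large fields and monopoles simultaneously.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

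In Maxwell's theory, written in four Euclidean dimensions, a closed electric current $\gamma$ has the free energy $\frac1{2b}\la\gamma,\Delta^{-1}\gamma\ra$, where $1/b$ is the square of the unit charge. For two parallel lines, this formula is Coulomb's law. The compact lattice theory of Wilson~\cite{Wil} replaces the quadratic Lagrangian by a periodic one. In a cube $\Lambda\subseteq\Z^4$, it is the probability measure
\begin{equation}\label{model}
\mu_\Lambda(d\theta)\propto\prod_{p}w\big(\di\theta(p)\big)\prod_e d\theta(e)
\end{equation}
on $1$-forms with values in $\R/2\pi\Z$, where $p$ and $e$ run over the plaquettes and the edges of $\Lambda$. We assume throughout that
\begin{equation}\label{actions}
w(\theta)=e^{-\beta v(\theta)}\qquad\text{or}\qquad w(\theta)=\sum_{k\in\Z}e^{-\frac\beta2(\theta+2\pi k)^2}.
\end{equation}
Here $v$ is even, $2\pi$-periodic, real-analytic, positive outside $2\pi\Z$, and $v(\theta)=\frac12\theta^2+O(\theta^4)$. The choice $v=1-\cos$ is the \emph{Wilson action}, and the second weight in~\eqref{actions} is the \emph{Villain action}.

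For large $\beta$, the model is expected to be in a \emph{Coulomb phase}: distant charges should interact as in Maxwell's theory, with a coupling $\bb$ renormalized by the nonlinearity and by the magnetic monopoles~\cite{BMK,Gut}. The classical theorems~\cite{Gut,FS,Kin} show that Wilson loops decay exponentially in their perimeter. The Coulomb interaction of two macroscopic loops is a term of order one in this divergent exponent. It is therefore invisible in the perimeter law, and it does not follow from a central limit theorem for the field. In this article we determine it.

Let $\gamma$ be a finitely supported integer $1$-form with $\delta\gamma=0$, that is, a sum of closed paths, and let $S$ be a finitely supported real $2$-form. We study
\begin{equation*}
W_\Lambda(\gamma,S):=\int e^{i\la\gamma,\theta\ra}\prod_p\frac{w(\di\theta(p)-S(p))}{w(\di\theta(p))}\,\mu_\Lambda(d\theta).
\end{equation*}
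The case $S=0$ is the Wilson loop expectation, and $\di S$ is an external magnetic current. The corresponding Maxwell energy is
\begin{equation}\label{maxwell}
\mathcal M_b(\gamma,S):=\frac1{2b}\la\gamma,\Delta^{-1}\gamma\ra+\frac b2\la\di S,\Delta^{-1}\di S\ra-i\la\di\Delta^{-1}\gamma,S\ra .
\end{equation}
We refer to Section~\ref{s.notation} for the notation. The currents we allow are essentially one-dimensional, in the following sense.

\begin{definition}\label{d.source}
A \emph{source} is a pair $u=(u^{\rm el},u^{\rm mag})$ of a real $1$-form and a real $3$-form, regarded as one function on edges and $3$-cells. Given $c_0,\alpha>0$, it is \emph{admissible} if $\sum_{c\in B_r(x)}|u(c)|\le c_0r^{1+\alpha}$ for all $x\in\Z^4$ and $r\ge1$.
\end{definition}

\begin{theorem}[Homogenization of the free energy]\label{t.main}
Let $\eta\in(0,1)$. There exist $c_0(\eta),\alpha(\eta)>0$ and $C(\eta),\beta_0(\eta,v)<\infty$ with the following property. For every $\beta\ge\beta_0$, there are a number $\bb\in[\beta/2,2\beta]$ and a translation covariant family of functions $\phi_c$ of admissible sources such that, whenever $u:=(\bb^{-1/2}\gamma,\bb^{1/2}\di S)$ is admissible,
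\begin{equation}\label{main}
W(\gamma,S):=\lim_{\Lambda\uparrow\Z^4}W_\Lambda(\gamma,S)=\exp\Big(-\mathcal M_{\bb}(\gamma,S)+\sum_c\phi_c(u)\Big).
\end{equation}
The number $\phi_c(u)$ is real if $u^{\rm mag}=0$. For all admissible $u,u'$ and $R\geq1$,
\begin{equation}\label{local}
|\phi_c(u)|\le C|u(c)|,\qquad |\phi_c(u)-\phi_c(u')|\le C|u(c)|\,R^{-2+\eta}\quad\text{if }u=u'\text{ in }B_R(c).
\end{equation}
The coupling $\bb$ does not depend on $\eta$, and $\bb/\beta\to1$ as $\beta\to\infty$.
\end{theorem}

In the next three statements, $\eta$ and $\beta\ge\beta_0$ are fixed and $W(\gamma):=W(\gamma,0)$. We set $c_1:=c_0/200$, and take $\beta_0$ so large that $c_1\sqrt{\beta_0}\ge1$. A \emph{charge} is an integer $q$ with $1\le q\le c_1\sqrt\beta$. For $x\in\Z^3\setminus\{0\}$, let $\gamma_{x,T}$ be a loop formed by the segments $\{0\}\times[0,T]$ and $\{x\}\times[0,T]$ and by two shortest paths joining their ends.

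\begin{theorem}[Coulomb's law]\label{t.coulomb}
For every charge $q$, the static potential $V_q(x):=-\lim_{T\to\infty}\frac1T\log W(q\gamma_{x,T})$ exists, and there is a constant $\mathfrak m_q$ such that
\begin{equation*}
V_q(x)=2\mathfrak m_q-\frac{q^2}{4\pi\bb|x|}+O\big(|x|^{-2+\eta}\big).
\end{equation*}
\end{theorem}

Since $|x|$ is the Euclidean norm, rotation invariance is restored at large distances. We next let the mesh tend to zero at fixed $\beta$. For two oriented curves of $\R^4$, put
\begin{equation*}
\mathcal G(\mathcal C,\mathcal C'):=\int_{\mathcal C}\int_{\mathcal C'}\frac{dx\cdot dy}{4\pi^2|x-y|^2}.
\end{equation*}
We say that closed lattice paths $\gamma^n$ \emph{approximate} a closed rectifiable curve $\mathcal C$ if they have length $O(n)$, if $n^{-1}\gamma^n\to\mathcal C$ uniformly up to parametrization, and if, for some $\rho>0$, they make at most $100r$ steps in each $B_r(x)$ with $1\le r\le\rho n$. Every simple closed regular $C^1$ curve can be approximated.

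\begin{theorem}[Continuum limit of Wilson loops]\label{t.loops}
Let $q_1,\dots,q_k$ be charges.
\begin{enumerate}
\item[(i)] If $\gamma_1^n,\dots,\gamma_k^n$ approximate pairwise disjoint curves $\mathcal C_1,\dots,\mathcal C_k$, then
\begin{equation*}
\lim_{n\to\infty}\frac{W\big(\sum_iq_i\gamma^n_i\big)}{\prod_iW(q_i\gamma_i^n)}=\exp\Big(-\frac1{\bb}\sum_{i<j}q_iq_j\,\mathcal G(\mathcal C_i,\mathcal C_j)\Big).
\end{equation*}
\item[(ii)] Let $\gamma_1,\dots,\gamma_k$ be pairwise disjoint simple closed lattice polygons, and let $\gamma_i^n$ be the dilation of $\gamma_i$ by the integer $n$. Denote by $|s|$ the length of a side $s$ and by $q_s$ the charge of its polygon. With constants $\mathfrak c_q$ which do not depend on the polygons,
\begin{multline*}
\log W\Big(\sum_iq_i\gamma_i^n\Big)=\sum_s\Big(-\mathfrak m_{q_s}n|s|+\frac{q_s^2}{4\pi^2\bb}\log(n|s|)+\mathfrak c_{q_s}\Big)\\
-\frac1{2\bb}\sum_{s\ne s'}q_sq_{s'}\,\mathcal G(s,s')+O(n^{-1+\eta}).
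\end{multline*}
\end{enumerate}
\end{theorem}

Thus, for polygons, the microscopic action survives in the limit only through $\bb$, a mass and a corner constant. The last result concerns external magnetic currents, whose strength is a continuous parameter. We identify a closed path of the dual lattice with a closed $3$-form.

\begin{theorem}[Duality]\label{t.dual}
Let $\gamma^n_1,\dots,\gamma_k^n$ be dual paths approximating pairwise disjoint curves $\mathcal C_1,\dots,\mathcal C_k$. If $\di S_i^n=g_i\gamma_i^n$ with $|g_i|\le c_1/\sqrt\beta$, then
\begin{equation*}
\lim_{n\to\infty}\frac{W\big(0,\sum_iS^n_i\big)}{\prod_iW(0,S_i^n)}=\exp\Big(-\bb\sum_{i<j}g_ig_j\,\mathcal G(\mathcal C_i,\mathcal C_j)\Big).
\end{equation*}
\end{theorem}

The homogenized magnetic coupling is therefore exactly the inverse of the homogenized electric coupling. This is the counterpart, for the Gibbs measure~\eqref{model}, of the commutation between homogenization and duality in~\cite[Theorem 3]{Dar}.

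\subsection{Related results}
Dario~\cite{Dar} proved quantitative homogenization for the minimizers of the random Lagrangians $\int\di u\wedge\mathbf a\,\di u$, with the Euclidean Maxwell equations as a motivation, and pointed to the associated Gibbs measures as a further object of study. That suggestion is our starting point. The perimeter law at weak coupling is due to Guth~\cite{Gut} and Fr\"ohlich and Spencer~\cite{FS} for the Villain action, and to King~\cite{Kin} for the Wilson action. Following the three-dimensional work of Gross~\cite{Gro}, Driver~\cite{Dri} proved convergence to the free field in the current sector, which does not contain the Wilson loops. Garban and Sep\'ulveda~\cite{GS} bounded from below the contribution of monopoles to the perimeter coefficient of the Villain theory. They raised the question~\cite[Section~1.3]{GS} of an effective coupling governing macroscopic Wilson loops, by analogy with the theorem of Dario and Wu~\cite{DW} on the Villain spin model. Theorems~\ref{t.main} and~\ref{t.loops} answer it, and cover the Wilson action as well. We know of no earlier proof of Coulomb's law for either action. In three dimensions the model confines at all couplings~\cite{GM,Tom}. For recent work on the analogous two-dimensional spin and height models, see~\cite{BPR,OAI,PW}.

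Our method belongs to the renormalization theory of dipole gases and gradient fields of Gaw\k{e}dzki and Kupiainen~\cite{GK} and Brydges and Yau~\cite{BY}; see also~\cite{Bry,ABKM}. From this literature we borrow polymer activities and the contraction by Taylor expansion. Finite-range decompositions come from~\cite{BGM}, their construction by polynomials from~\cite{Bau}, and the tuning of a parameter by nested intervals from~\cite{BS}. The monopole representation goes back to~\cite{BMK}. The main new ingredient is the norm of Section~\ref{s.norms}, a many-variable, scale-dependent relative of Feichtinger's algebra~\cite{Fei}.

\subsection{Further outlook and conjecture}
Our proof needs $\beta$ to be large, and the exponent in Theorem~\ref{t.coulomb} is probably not optimal.

\begin{conjecture}
For the Wilson and Villain actions and $q=1$, Theorem~\ref{t.coulomb} holds with an error $O(|x|^{-3})$ at every $\beta$ in the interior of the perimeter law phase.
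\end{conjecture}

\subsection{Outline of the proof}
A Fourier expansion turns $W_\Lambda(\gamma,0)$ into a sum over integer electric fluxes with divergence $\gamma$. By Poisson summation, this is the factor $e^{-\mathcal M_b}$, for a parameter $b$ of our choice, times a Gaussian expectation. Two features keep this expectation outside the standard theory. For the Wilson action the flux weights decay like $1/n!$, so the perturbation grows almost as fast as the Gaussian density decays. Moreover, a monopole loop has a cost proportional to its length, but it couples to the field on a spanning surface.

We write every function of the field $z$ as a superposition of exponentials $e^{\la\xi,z\ra}$, with $\xi$ a complex $2$-form. The real part $D$ of $\xi$ accounts for large fields, and the imaginary part for monopoles. An integration with covariance $Q_{j+1}$ multiplies such an exponential by a factor of modulus at most $e^{\frac12\la D,Q_{j+1}D\ra}$. We give it the weight $e^{\frac12\la D,N_jD\ra}$, where $Q_{j+1}\le N_j-N_{j+1}$, so these factors telescope with no loss. Because the operator $N_j$ has finite range, the weight also factorizes over distant regions.

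In this norm the renormalization map is analytic. In the absence of sources, it contracts up to a quadratic term. By symmetry that term is a multiple of $|z|^2$, and it is removed by the choice $b=\bb$. The field of the currents is then inserted scale by scale. Changing the current on one edge changes the free energy produced at length $\ell$ by $O(\ell^{-2+\eta})$, and this gives~\eqref{local}.

\subsection{Organization of the paper}
Section~\ref{s.forms} contains the decomposition of the Laplacian and the dual representation. Section~\ref{s.norms} introduces the norms. The coupling $\bb$ is constructed in Section~\ref{s.rg}. Theorem~\ref{t.main} is proved in Section~\ref{s.source} and the other theorems in Section~\ref{s.cons}. Appendix~\ref{app} treats the weight of a single plaquette.

\subsection{Convention for constants}
The argument uses a large odd integer $L$, chosen at the end in terms of $\eta$. From now on, $C$ denotes an absolute constant, while $C_L$ and $c_L$ may depend on $L$. None of them depends on the scale, on $\Lambda$ or on $\beta$. In Sections~\ref{s.forms}--\ref{s.source}, $o(1)$ is a quantity depending only on $\beta$ and $v$ which tends to zero as $\beta\to\infty$.

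\subsection{Notation and assumptions}\label{s.notation}

\subsubsection{Discrete forms}
The letter $\Lambda$ denotes a finite cube or $\Z^4$ itself. A $k$-cell is a set $x+[0,1]^I$, with base point $x\in\Z^4$ and $|I|=k$. It lies in $Y\subseteq\Z^4$ if all its vertices do. Distances and diameters refer to the supremum norm, and $B_r(x)$ is the set of cells with base point within distance $r$ of $x$. A $k$-form is a function on the $k$-cells of $\Lambda$. We write $\la f,g\ra:=\sum_cf(c)g(c)$, with no complex conjugation, and $\|f\|_1:=\sum_c|f(c)|$. We denote by $\di$ the coboundary operator of $\Lambda$, by $\delta$ its transpose, and by $\Delta:=\di\delta+\delta\di$ the Laplacian, whose spectrum lies in $[0,16]$. The symbol $\nabla$ stands for any difference between neighbouring parallel cells of $\Lambda$. For a $2$-form $z$, we regard the six values $z(x)$ on the plaquettes based at $x$ as a constant $2$-form.

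\subsubsection{Blocks and polymers}
Let $\ell_j:=5L^j$. A \emph{$j$-block} is the set of lattice points of a cube of side $\ell_j$ centred at a point of $\ell_j\Z^4$. Two sets \emph{touch} if their distance is at most $1$. A \emph{$j$-polymer} is a finite nonempty union of $j$-blocks which is connected for this relation. For a finite union $Y$ of $j$-blocks, $|Y|$ is its number of blocks, $\overline Y$ is the union of the $(j+1)$-blocks meeting it, and
\begin{equation*}
Y^+:=\{x:\dist(x,Y)\le\ell_j/5\},\qquad Y^*:=\{x:\dist(x,Y)\le\diam Y+\ell_j\}.
\end{equation*}
A polymer $X$ is \emph{small} if $|X|\le L/20$. In that case the $1$-neighbourhood of $X^*$ is contained in $(\overline X)^+$, the latter being taken at scale $j+1$.

Fix $A\ge8$ such that at most $(A/4)^n$ polymers with $n$ blocks contain a given block. Cutting a walk around a spanning tree of $X$ into pieces of $L$ blocks gives $|\overline X|\le16(1+2|X|/L)$. Hence, for $L$ large,
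\begin{equation}\label{closure}
(2A^3)^{|\overline X|}\le C\,2^{|X|}.
\end{equation}

\section{Some results on discrete differential forms}\label{s.forms}

\subsection{A finite-range decomposition}

\begin{lemma}\label{l.frd}
Let $N_{-1}:=1$ and $N_0:=1-\Delta/32$. There are operators $N_j$, $j\geq1$, such that, with
\begin{equation*}
\Gamma_j:=\Delta^{-1}(N_{j-1}-N_j),\qquad Q_j:=\delta\Gamma_j\di,
\end{equation*}
the following holds for $j\ge0$ and $a,a'\in\{0,1\}$.
\begin{enumerate}
\item[(i)] $N_j$ and $\Gamma_j$ are polynomials in $\Delta$ of degree at most $\ell_j/2$, and these polynomials do not depend on $\Lambda$. The operator $N_j$ is bounded below by a positive number, and $0\le Q_j\le N_{j-1}-N_j$.
\item[(ii)] On $2$-forms, the kernel of $N_j$ satisfies $|\nabla_x^a\nabla_y^{a'}N_j(x,y)|\le C\ell_j^{-4-a-a'}$.
\item[(iii)] If $e$ is an edge and $c$ is a $3$-cell, then, pointwise,
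\begin{equation*}
|\Gamma_{j+1}\mathbf 1_e|+|\Gamma_{j+1}\mathbf 1_c|\le C\ell_j^{-2},\qquad|\nabla^a\di\Gamma_{j+1}\mathbf 1_e|+|\nabla^a\delta\Gamma_{j+1}\mathbf 1_c|\le C\ell_j^{-3-a}.
\end{equation*}
\end{enumerate}
Moreover $\sum_j\Gamma_j=\Delta^{-1}$ on $1$-forms and $3$-forms, and this kernel converges pointwise to that of $\Z^4$ as $\Lambda\uparrow\Z^4$.
\end{lemma}

\begin{proof}
The formula $F_n(16\sin^2y)=\sin^2(ny)/(n\sin y)^2$ defines a polynomial of degree $n-1$. It satisfies $F_n(0)=1$ and $0\le F_n(\lambda)\le\min(1,16/(n^2\lambda))$ on $[0,16]$, where $F_n$ and $F_{n+1}$ have no common zero. Put
\begin{equation*}
N_j:=N_{j-1}\Big(\frac{F_{n_j}(\Delta)+F_{n_j+1}(\Delta)}2\Big)^4,\qquad n_j:=\lfloor L^j/4\rfloor .
\end{equation*}
Then (i) holds, because $N_{j-1}-N_j=Q_j+\di\Gamma_j\delta$ and $\Gamma_j\ge0$. Also $N_j\le C(1+\ell_j^2\Delta)^{-4}$ and $\Gamma_{j+1}\le\Delta^{-1}N_j$.

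In a cube with $n^4$ vertices, $\Delta$ acts on the component $I$ as a sum of one-dimensional Laplacians, of Dirichlet type in the directions of $I$ and of Neumann type in the others. For $I\ne\emptyset$, its normalized eigenforms are products of sines and cosines with wave numbers $k\in\frac\pi n\Z^4\setminus\{0\}$ and eigenvalues comparable to $|k|^2$. They are bounded by $Cn^{-2}$, and each application of $\nabla$, $\di$ or $\delta$ produces a factor $C|k|$. Thus (ii) and (iii) follow from
\begin{equation*}
n^{-4}\sum_{k\ne0}|k|^m(1+\ell^2|k|^2)^{-4}\le C\ell^{-4-m}\qquad(-2\le m\le2),
\end{equation*}
which holds both for $\ell\le n$ and for $\ell>n$. In $\Z^4$ the sum is replaced by an integral. The last assertion follows from (i), (iii) and the upper bound on $N_j$.
\end{proof}

\subsection{Solvability of the equation $\di M=m$}
A \emph{monopole current} is a finitely supported integer $3$-form $m$ of $\Lambda$ with $\di m=0$. Two $3$-cells are adjacent if they are faces of a common $4$-cell of $\Lambda$. The connected components of a monopole current are again monopole currents.

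\begin{lemma}\label{l.primitive}
One can assign to each monopole current an integer $2$-form $M_m$ with $\di M_m=m$ and $\|M_m\|_1\le C\|m\|_1^2$. The assignment is odd, additive over components, and commutes with translations of $(\Lambda,m)$. If $m$ is connected, $M_m$ is supported within distance $\diam(\supp m)+5$ of $\supp m$, and it does not depend on $\Lambda$ when no cell of $m$ lies in the boundary of $\Lambda$.
\end{lemma}

\begin{proof}
Let $m$ be connected. The centres of the $4$-cells of $\Z^4$ which meet $\Lambda$ form a dual cube. In it, $m$ is a sum of closed paths and of paths with both ends on the boundary, of total length $\|m\|_1$, and we look for a $2$-chain bounded by them modulo the boundary. A closed path of length $l$ bounds a $2$-chain of mass at most $l^2$ inside its bounding box: sort its steps by direction, using transpositions of consecutive steps. A path of the second kind can be closed along the boundary with at most $Cl$ steps. This can be done inside its bounding box, unless its ends lie on opposite faces, in which case the support condition is empty. We make this choice for one current in each orbit of the translations and of $m\mapsto-m$, and extend by covariance and additivity.
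\end{proof}

\subsection{The dual representation}
Let $|t|\le\frac12$ and $b:=(1+t)\beta$. For a complex measure $\nu$ on $\mathbb C$, put
\begin{equation*}
\|\nu\|:=\int e^{\frac12(\re\xi)^2+10|\xi|}\,|\nu|(d\xi).
\end{equation*}
The next lemma, proved in Appendix~\ref{app}, is the only place where~\eqref{actions} is used.

\begin{lemma}\label{l.packet}
The Fourier coefficients of $w$ are proportional to $\psi(n/\sqrt b)$, $n\in\Z$, for a real even Schwartz function
\begin{equation*}
\psi(z)=e^{-z^2/2}\Big(1+\int_{\mathbb C}e^{\xi z}\,\nu(d\xi)\Big).
\end{equation*}
The measure $\nu$ is continuous in $t$ for the norm above, and $\|\nu-t\nu_*\|\le Ct^2+o(1)$. Here $\nu_*$ is a fixed measure with $\|\nu_*\|\le C$ and $\int e^{\xi z}\nu_*(d\xi)=-z^2/2$.
\end{lemma}

For a finite set $Y$, we define a measure $\pi_Y$ on complex $2$-forms. Take the counting measure on the monopole currents $m$ supported in $Y$. For each plaquette $p$ of $Y\cap\Lambda$, integrate a variable $\xi'(p)$ against the sum of $\nu$ and the unit mass at $0$. Then $\pi_Y$ is the image of this product measure under
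\begin{equation}\label{xi}
(m,\xi')\longmapsto\xi:=\xi'+2\pi i\sqrt b\,M_m .
\end{equation}
When $\Lambda$ is finite, $Q:=\delta\Delta^{-1}\di=\sum_jQ_j$ is the orthogonal projection of $2$-forms onto $\ker\delta$. For a source $u$, we set
\begin{equation}\label{Zu}
\mathcal Z_\Lambda(u):=\int e^{\frac12\la\xi,Q\xi\ra+\la\xi,E\ra}\,\pi_\Lambda(d\xi),\qquad E:=\di\Delta^{-1}u^{\rm el}+i\,\delta\Delta^{-1}u^{\rm mag},
\end{equation}
the sum over $m$ being performed last.

\begin{proposition}\label{p.dual}
Let $\Lambda$ be a finite cube containing the supports of $\gamma$ and $S$, and let $u=(b^{-1/2}\gamma,b^{1/2}\di S)$. If $|\re E|\le1$, then, with the operators of $\Lambda$ in~\eqref{maxwell},
\begin{equation*}
W_\Lambda(\gamma,S)=e^{-\mathcal M_b(\gamma,S)}\,\mathcal Z_\Lambda(u)/\mathcal Z_\Lambda(0).
\end{equation*}
\end{proposition}

\begin{proof}
We omit factors which do not depend on $(\gamma,S)$. Expanding each weight in a Fourier series and integrating over $\theta$ gives
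\begin{equation*}
W_\Lambda(\gamma,S)\propto\sum_{n\text{ integer},\ \delta n=\gamma}e^{i\la n,S\ra}\prod_p\psi\big(n(p)/\sqrt b\big).
\end{equation*}
The integer points of $\ker\delta$ form a primitive lattice, so its dual lattice in $\ker\delta$ consists of the forms $QM$ with $M$ integer. By Lemma~\ref{l.primitive}, these are the forms $QM_m$, each occurring once. If $n_0$ is an integer form and $\delta n=\delta n_0=\gamma$, then $\la QM_m,n-n_0\ra\equiv\la M_m,n\ra$ modulo $1$. Poisson summation therefore replaces the sum over $n$ by an integral over the affine space $\{\delta n=\gamma\}$, with the additional factor $e^{2\pi i\la M_m,n\ra}$, followed by a sum over $m$.

Write $n=\sqrt b(\zeta+\re E)$ with $\zeta\in\ker\delta$. The two terms are orthogonal, and $\la\re E,\re E\ra=b^{-1}\la\gamma,\Delta^{-1}\gamma\ra$. By Lemma~\ref{l.packet}, we obtain
\begin{equation*}
W_\Lambda(\gamma,S)\propto e^{-\frac1{2b}\la\gamma,\Delta^{-1}\gamma\ra+i\la\di\Delta^{-1}\gamma,S\ra}\int e^{\la\xi,\re E\ra}\,\mathbb E\big[e^{\la\xi+i\sqrt bS,\zeta\ra}\big]\,\pi_\Lambda(d\xi),
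\end{equation*}
where $\zeta$ is Gaussian with covariance $Q$. For each $m$, Fubini's theorem applies since $Q\le1$ and $\|\nu\|<\infty$. It remains to compute the expectation and to note that $\sqrt b\,QS=\im E$.
\end{proof}

\section{Functional inequalities for superpositions of exponentials}\label{s.norms}

\subsection{The norms}
Let $\mathcal T_j$ be the set of real $2$-forms $f$ with $|f|\le2^j\ell_j^{-2}$ and $|\nabla f|\le2^j\ell_j^{-3}$ everywhere. Let
\begin{equation*}
\Sh_j:=\big\{f+i\,\delta g\ :\ f,\delta g\in\mathcal T_j,\ g\text{ a real $3$-form with }|g|\le2^j\ell_j^{-1}\big\}.
\end{equation*}
These sets are convex and symmetric. The size $\ell_j^{-2}$ is that of the Gaussian field at length $\ell_j$, and the factor $2^j$ leaves room for the exponent $\alpha$ in Definition~\ref{d.source}. For a finitely supported complex $2$-form $\xi$, define
\begin{equation*}
|\xi|_j:=\sup_{f\in\mathcal T_j}|\la\xi,f\ra|,\qquad[\xi]_j:=\sup_{E\in\Sh_j}\re\la\xi,E\ra .
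\end{equation*}
We have $\mathcal T_{j+1}\subseteq2L^{-2}\mathcal T_j$ and $\Sh_{j+1}\subseteq2L^{-1}\Sh_j$, and so
\begin{equation}\label{scaling}
|\xi|_{j+1}\le2L^{-2}|\xi|_j,\qquad[\xi]_{j+1}\le2L^{-1}[\xi]_j,\qquad 0\le[\xi]_j\le\sup_{E\in\Sh_j}|\la\xi,E\ra|\le2|\xi|_j.
\end{equation}
With $D:=\re\xi$, the weight of $\xi$ is
\begin{equation*}
\omega_j(\xi):=\exp\Big(\tfrac12\la D,N_jD\ra+[\xi]_j+|\xi|_j^{1/2}\Big).
\end{equation*}
Lemma~\ref{l.frd}(ii) shows that $N_jD\in C|D|_j\mathcal T_j$, whence $\la D,N_jD\ra\le C|\xi|_j^2$. In particular,
\begin{equation}\label{unitball}
\omega_j(\xi)\le C\qquad\text{if }|\xi|_j\le2 .
\end{equation}

\begin{definition}
Let $Y$ be a finite union of $j$-blocks. A complex $2$-form $\xi$ is \emph{attached to $Y$} if it is supported in $Y^*$, while $\re\xi$ and $\di\xi$ are supported in $Y^+$. The space $\F_j(Y)$ consists of the functions of a real $2$-form $z$ which can be written
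\begin{equation}\label{rep}
F(z)=\int e^{\la\xi,z\ra}\,\lambda(d\xi),\qquad\int\omega_j\,d|\lambda|<\infty,
\end{equation}
with $\lambda$ a complex measure on the forms attached to $Y$. The norm $\|F\|_{j,Y}$ is the infimum of $\int\omega_j\,d|\lambda|$ over these representations.
\end{definition}

Since $N_j$ is bounded below, the integral converges, and evaluation at each $z$ is continuous. Hence $\F_j(Y)$ is a quotient of a Banach space by a closed subspace, and is a Banach space. We have $|F(0)|\le\|F\|_{j,Y}$ and $\|1\|_{j,Y}=1$, and enlarging $Y$ does not increase the norm.

\begin{proposition}[Products]\label{p.product}
If $Y$ and $Y'$ do not touch, then $\|FF'\|_{j,Y\cup Y'}\le\|F\|_{j,Y}\|F'\|_{j,Y'}$.
\end{proposition}

\begin{proof}
The product is represented by the convolution of the two measures. The sets $Y^+$ and $(Y')^+$ are at distance larger than $\ell_j/2$, so $\la\re\xi,N_j\re\xi'\ra=0$. The other two terms in $\log\omega_j$ are subadditive. Thus $\omega_j(\xi+\xi')\le\omega_j(\xi)\omega_j(\xi')$.
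\end{proof}

\subsection{Gaussian integration}
For $F$ as in~\eqref{rep} and $E\in\frac12\Sh_j$, set
\begin{equation*}
I_EF(z):=\int e^{\la\xi,z\ra}\,e^{\frac12\la\xi,Q_{j+1}\xi\ra+\la\xi,E\ra}\,\lambda(d\xi).
\end{equation*}
For real $E$, this is $\mathbb E[F(z+\zeta+E)]$ with $\zeta$ Gaussian of covariance $Q_{j+1}$. The general case is obtained by analytic continuation in the direction $\im E$. So $I_EF$ does not depend on the choice of $\lambda$.

\begin{proposition}[Integration]\label{p.int}
Let $F\in\F_j(Y)$ and $E,E'\in\frac12\Sh_j$, with $E-E'\in\tau\Sh_j$. Then
\begin{equation*}
\|I_EF\|_{j+1,\overline Y}\le\|F\|_{j,Y},\qquad\|I_EF-I_{E'}F\|_{j+1,\overline Y}\le C\tau\|F\|_{j,Y}.
\end{equation*}
If $F'\in\F_j(Y')$ and $\overline Y$, $\overline{Y'}$ do not touch, then $I_E(FF')=I_EF\,I_EF'$.
\end{proposition}

\begin{proof}
We have $\re\la\xi,Q_{j+1}\xi\ra\le\la D,Q_{j+1}D\ra\le\la D,(N_j-N_{j+1})D\ra$. Together with~\eqref{scaling}, this gives the basic inequality
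\begin{equation}\label{telescope}
\big|e^{\frac12\la\xi,Q_{j+1}\xi\ra}\big|\,e^{\frac12[\xi]_j}\,\omega_{j+1}(\xi)\le\omega_j(\xi)\,e^{-\frac12|\xi|_j^{1/2}}.
\end{equation}
The two estimates follow, since $|e^{\la\xi,E\ra}|\le e^{\frac12[\xi]_j}$ and $|e^{\la\xi,E\ra}-e^{\la\xi,E'\ra}|\le2\tau|\xi|_je^{\frac12[\xi]_j}$. For the last claim, $\la\xi,Q_{j+1}\xi'\ra=\la\di\xi,\Gamma_{j+1}\di\xi'\ra=0$ by the finite range of $\Gamma_{j+1}$.
\end{proof}

\subsection{Taylor remainders}
We denote by $G^{(k)}$ the term of degree $k$ in the Taylor expansion of $G$ at $z=0$.

\begin{proposition}[Taylor estimates]\label{p.taylor}
Let $X$ be a $j$-polymer, $\|F\|_{j,X}\le1$, $E\in\frac12\Sh_j$ and $G:=I_EF$.
\begin{enumerate}
\item[(i)] For every constant $2$-form $h$, one has $|G^{(2)}(h)|\le C4^{-j}\ell_j^4|h|^2$.
\item[(ii)] If $X$ is small and $k\in\{1,2,3\}$, then $\|G-\sum_{i<k}G^{(i)}\|_{j+1,\overline X}\le CL^{-2k}$.
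\item[(iii)] If $X$ is small, $X^*\subseteq\Lambda$ and $x\in X$, then $z\mapsto G^{(2)}(z)-G^{(2)}(z(x))$ has norm at most $C|X|L^{-5}$ in $\F_{j+1}(\overline X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By~\eqref{telescope}, $G$ is represented by a measure $\lambda$ on forms attached to $X$ such that
\begin{equation}\label{moment}
\int(1+|\xi|_j)^3\,\omega_{j+1}(\xi)\,|\lambda|(d\xi)\le C.
\end{equation}
Since $h\in2^{-j}\ell_j^2|h|\,\mathcal T_j$, this proves (i).

Let $U$ be a $(j+1)$-polymer, and suppose that all complex combinations of $\xi_1,\xi_2$ are attached to $U$. Apply Cauchy's formula to $(a_1,a_2)\mapsto e^{\la a_1\xi_1+a_2\xi_2,z\ra}$ on the circles $|a_i|=1/|\xi_i|_{j+1}$. This represents the Taylor coefficients in the form~\eqref{rep}, and~\eqref{unitball} gives
\begin{equation}\label{monomial}
\|\la\xi_1,\cdot\ra\|_{j+1,U}\le C|\xi_1|_{j+1},\qquad\|\la\xi_1,\cdot\ra\la\xi_2,\cdot\ra\|_{j+1,U}\le C|\xi_1|_{j+1}|\xi_2|_{j+1}.
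\end{equation}
When $X$ is small, every complex form supported in $X^*$ is attached to $\overline X$. For such a form,
\begin{equation*}
\Big\|e^{\la\xi,\cdot\ra}-\sum_{i<k}\frac{\la\xi,\cdot\ra^i}{i!}\Big\|_{j+1,\overline X}\le C|\xi|_{j+1}^k\,\omega_{j+1}(\xi).
\end{equation*}
Indeed, if $|\xi|_{j+1}\le\frac12$, the function equals $\frac1{2\pi i}\oint e^{\la a\xi,\cdot\ra}\frac{da}{a^k(a-1)}$ over $|a|=1/|\xi|_{j+1}$. Otherwise we bound its terms separately. Integrating against $\lambda$ and using~\eqref{scaling} and~\eqref{moment} proves (ii).

For (iii), let $\xi_x$ be the form carried by the plaquettes based at $x$ such that $\la\xi_x,z\ra=\la\xi,z(x)\ra$. Testing $\xi$ against constants gives $|\xi_x|_{j+1}\le2L^{-2}|\xi|_j$. If $f\in\mathcal T_{j+1}$, then $|f-f(x)|\le C|X|\ell_j2^j\ell_{j+1}^{-3}$ on $X^*$. Truncating each component of $f-f(x)$ at this level leaves it unchanged on $X^*$ and yields an element of $C|X|L^{-3}\mathcal T_j$. Thus $|\xi-\xi_x|_{j+1}\le C|X|L^{-3}|\xi|_j$. We conclude by~\eqref{monomial}, with $\xi_1=\xi-\xi_x$ and $\xi_2=\xi+\xi_x$, and by~\eqref{moment}.
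\end{proof}

\section{Quantitative renormalization}\label{s.rg}

In this section we define the renormalization map, show that it contracts up to one direction, and choose $b$ so that its iterates tend to zero.

\subsection{The renormalization map and its basic properties}
A \emph{$j$-activity} is a family $K(X)\in\F_j(X)$ indexed by the $j$-polymers, with $K(X)=0$ if some block of $X$ misses $\Lambda$. We use the three norms $\sup_X\rho^{|X|}\|K(X)\|_{j,X}$ given by $\rho=A$, $2A$ and $A^3$, and denote them by
\begin{equation*}
\|K\|_j\le\|K\|_j^+\le\|K\|_j^\sharp.
\end{equation*}
They also apply to families of numbers. For a finite union $Y$ of $j$-blocks, let
\begin{equation*}
\Xi_Y(K):=\sum_{\{X_1,\dots,X_n\}}\ \prod_{i=1}^nK(X_i),
\end{equation*}
where the sum is over the sets of pairwise non-touching polymers in $Y$, including the empty set.

We use the theorem of Koteck\'y and Preiss~\cite{KP} in the following form. If complex numbers $a(X)$ satisfy $\sum_{X\text{ touching }X'}|a(X)|e^{|X|}\le|X'|$ for every polymer $X'$, then $\Xi_Y(a)\ne0$, and the analytic branch of its logarithm which vanishes at $a=0$ satisfies $|\log\Xi_Y(a)|\le\sum_{X\subseteq Y}|a(X)|e^{|X|}$.

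\begin{lemma}[Normalization]\label{l.norm}
There are analytic maps $K\mapsto\widehat K$ and $K\mapsto\en$, defined for $\|K\|_j^\sharp<1/81$ and taking values in the activities and in the families of numbers respectively, such that $\|\widehat K\|_j^+\le1$, $\|\en\|_j^+\le1$ and
\begin{equation*}
\Xi_Y(K)=\exp\Big(\sum_{X\subseteq Y}\en(X)\Big)\,\Xi_Y(\widehat K),\qquad\widehat K(X)(0)=0.
\end{equation*}
Both vanish at $K=0$, where the differential of $K\mapsto\widehat K$ is $K\mapsto K-K(0)$.
\end{lemma}

\begin{proof}
With sums over unions of blocks $Y\subseteq X$, define
\begin{equation}\label{mobius}
\widehat K(X):=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}\frac{\Xi_Y(K)}{\Xi_Y(K)(0)},\qquad\en(X):=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}\log\Xi_Y(K)(0).
\end{equation}
For disconnected $X$, the first expression factorizes over the components and the second vanishes. The identity follows by M\"obius inversion.

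For the bounds, introduce a complex parameter $|y_B|\le4A+1$ for each block, and let $K_y(X):=K(X)\prod_{B\subseteq X}y_B$. Then $\sum_{X\supseteq B}e^{|X|}\|K_y(X)\|_{j,X}\le\|K\|_j^\sharp$. By Proposition~\ref{p.product} and the Koteck\'y--Preiss theorem, $\Xi_X(K_y)/\Xi_X(K_y)(0)$ and $\log\Xi_X(K_y)(0)$ are analytic in $(K,y)$, with norm at most $2^{|X|}$. The sums~\eqref{mobius} are obtained by taking, for each $B\subseteq X$, the difference between the values at $y_B=1$ and $y_B=0$. By Cauchy's formula, each difference gains a factor $1/(4A)$. The differential is read off from~\eqref{mobius}.
\end{proof}

\begin{proposition}[One step]\label{p.step}
Let $\|K\|_j\le c_L$ and $E\in\frac12\Sh_j$. There are a $(j+1)$-activity $\mathcal R_EK$, vanishing at $z=0$, and numbers $\en_{K,E}(U)$ such that, for each finite union $Y$ of $(j+1)$-blocks,
\begin{equation*}
I_E\,\Xi_Y(K)=\exp\Big(\sum_{U\subseteq Y}\en_{K,E}(U)\Big)\,\Xi_Y(\mathcal R_EK).
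\end{equation*}
We have $\mathcal R_E0=0$. If $\mathcal L_EK(U):=\sum_{\overline X=U}\big(I_EK(X)-I_EK(X)(0)\big)$, if $(K',E')$ is a second such pair and if $E-E'\in\tau\Sh_j$, then
\begin{align}
\|\mathcal R_EK-\mathcal R_{E'}K'-\mathcal L_E(K-K')\|_{j+1}^+&\le C_L\big(\|K\|_j+\|K'\|_j\big)\big(\|K-K'\|_j+\tau\big),\label{nonlin}\\
\|\en_{K,E}-\en_{K',E'}\|^+_{j+1}&\le C_L\big(\|K-K'\|_j+\tau\|K'\|_j\big).\label{enlip}
\end{align}
\end{proposition}

\begin{proof}
For a $(j+1)$-polymer $U$, let $K^\sharp(U)$ be the sum of $I_E\prod_iK(X_i)$ over the sets of pairwise non-touching $j$-polymers with $\bigcup_i\overline{X_i}=U$. The factorization in Proposition~\ref{p.int} gives $I_E\Xi_Y(K)=\Xi_Y(K^\sharp)$. By Propositions~\ref{p.product} and~\ref{p.int} and by~\eqref{closure},
\begin{equation}\label{reblock}
(2A^3)^{|U|}\|K^\sharp(U)\|_{j+1,U}\le\exp\Big(\sum_{X\subseteq U}(2A^3)^{|\overline X|}\|K(X)\|_{j,X}\Big)-1\le e^{CL^4\|K\|_j|U|}-1.
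\end{equation}
Hence $K\mapsto K^\sharp$ is analytic on a small ball, where $\|K^\sharp\|^\sharp_{j+1}\le CL^4\|K\|_j$. In the same way, replacing $E$ by $E'$ changes $K^\sharp$ by at most $CL^4\tau\|K\|_j$. We define $\mathcal R_EK$ and $\en_{K,E}$ by applying Lemma~\ref{l.norm} to $K^\sharp$. These are bounded analytic functions of $K$, and the differential of $\mathcal R_E$ at $0$ is $\mathcal L_E$. Cauchy's estimates on a smaller ball give~\eqref{nonlin} and~\eqref{enlip}.
\end{proof}

\subsection{Contraction of the linearized map}
The direction which does not contract is the activity $H_j$. It vanishes on polymers with several blocks, and on a block it is
\begin{equation*}
H_j(B)(z):=\frac{4^{-j}}2\sum_{x\in B,\ \dist(x,\Lambda^c)>1}|z(x)|^2 .
\end{equation*}
By~\eqref{monomial}, for $x$ in a $(j+1)$-block $B$ and plaquettes $p,p'$ based at $x$,
\begin{equation}\label{pointquad}
\|z(p)z(p')\|_{j+1,B}\le C4^j\ell_{j+1}^{-4},\qquad\text{and hence}\qquad\|H_{j+1}\|_{j+1}\le C.
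\end{equation}
For a $j$-activity of $\Z^4$, we define its coefficient $\sigma_j(K)$ by the identity
\begin{equation}\label{sigma}
\sum_{X\ni x}\frac{(I_0K(X))^{(2)}(h)}{|X|\,\ell_j^4}=\sigma_j(K)\,\frac{4^{-j-1}}2|h|^2
\end{equation}
for $x=0$ and $h=\di x_1\wedge\di x_2$. This is a linear functional with $\sigma_j(H_j)=4$. By Proposition~\ref{p.taylor}(i), $|\sigma_j(K)|\le C\|K\|_j$.

Call $K$ \emph{symmetric} if the restrictions of the functions $I_0K(X)$ to constant forms are covariant under the isometries of $\Z^4$ which preserve the partition into $j$-blocks. Then~\eqref{sigma} holds for all $x$ and $h$. Indeed, the coordinate reflections make the quadratic form on the left diagonal, and the permutations make its six entries equal.

\begin{proposition}[Contraction]\label{p.contract}
\leavevmode
\begin{enumerate}
\item[(i)] Let $x\in\Z^4$ and $E\in\frac12\Sh_j$. If $K(X)=0$ whenever $\dist(X,x)>4|X|\ell_j$, then $\|\mathcal L_EK\|_{j+1}^+\le CL^{-2}\|K\|_j$.
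\item[(ii)] Let $K$ be a symmetric activity of $\Z^4$. Let $K^\Lambda$ be an activity of $\Lambda$ which is even in $z$, and such that $K^\Lambda(X)=K(X)$ whenever $\dist(X,\Lambda^c)>4|X|\ell_j$. Then
\begin{equation*}
\|\mathcal L_0K^\Lambda-\sigma_j(K)H_{j+1}\|_{j+1}\le CL^{-1}\max\big(\|K\|_j,\|K^\Lambda\|_j\big).
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
We normalize the activities to have norm at most $1$. By~\eqref{closure} and the choice of $A$, the polymers with $n$ blocks which contain a given block satisfy
\begin{equation}\label{count}
\sum_{X\supseteq B,\ |X|=n}(2A)^{|\overline X|}\|K(X)\|_{j,X}\le C2^{-n}.
\end{equation}
In both statements, the polymers which are not small therefore contribute at most $CL^42^{-L/20}\le CL^{-2}$. In (i), a polymer with $n$ blocks and $K(X)\neq0$ contains one of $Cn^4$ given blocks. So (i) follows from~\eqref{count} and Proposition~\ref{p.taylor}(ii) with $k=1$.

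For (ii), call $X$ \emph{regular} if it is small, lies in a single $(j+1)$-block, and satisfies $\dist(X,\Lambda^c)>4|X|\ell_j$. Fix a $(j+1)$-block $B'$. Consider the small irregular polymers with $n$ blocks which meet $B'$ and $\Lambda$. They lie within distance $Cn\ell_j$ of a face of $B'$ or of $\Lambda$, so each contains one of $CnL^3$ given blocks. By evenness, Proposition~\ref{p.taylor}(ii) applies to them with $k=2$. Their total contribution is at most $CL^3L^{-4}$.

For a regular $X\subseteq B'$, let $G_X:=I_0K(X)$. By Proposition~\ref{p.taylor}(ii) with $k=3$ and by Proposition~\ref{p.taylor}(iii), we may replace $G_X-G_X(0)$ by the average of $G_X^{(2)}(z(x))$ over $x\in X$. The total error is at most $CL^4(L^{-6}+L^{-5})$. What remains is
\begin{equation*}
\sum_{x\in B',\ \dist(x,\Lambda^c)>1}\ \ \sum_{X\ni x\text{ regular}}\frac{G_X^{(2)}(z(x))}{|X|\,\ell_j^4}.
\end{equation*}
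If we extend the inner sum to all polymers of $\Z^4$, we obtain $\sigma_j(K)H_{j+1}(B')$ by~\eqref{sigma}. By Proposition~\ref{p.taylor}(i) and~\eqref{pointquad}, each added polymer contributes at most $CL^{-4}\|K(X)\|_{j,X}$ after summation over $x$. The same count as above bounds the sum of these terms by $CL^{-1}$.
\end{proof}

\subsection{The initial activity}
The first integration, with covariance $Q_0=\delta\di/32$, is the one which makes monopoles rare. For a finite union $Y$ of $0$-blocks and $E\in\frac12\Sh_0$, let
\begin{equation*}
Z_{Y,E}(z):=\int e^{\la\xi,z\ra}\,e^{\frac12\la\xi,Q_0\xi\ra+\la\xi,E\ra}\,\pi_Y(d\xi).
\end{equation*}

\begin{lemma}\label{l.init}
For $|t|$ small and $\beta$ large, there are a $0$-activity $K_0$, vanishing at $z=0$, and numbers $\en_0(X)$ such that
\begin{equation*}
Z_{Y,E}=\exp\Big(\sum_{X\subseteq Y}\en_0(X)\Big)\Xi_Y(K_0),\qquad\|K_0\|_0\le C|t|+o(1).
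\end{equation*}
Changing $E$ by an element of $\tau\Sh_0$ changes $K_0$ and $\en_0$ by at most $(C|t|+o(1))\tau$ in the norm $\|\cdot\|_0^+$. If $\Lambda=\Z^4$ and $E=0$, then $|\sigma_0(K_0)+4t|\le Ct^2+o(1)$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We show that, for $\xi$ as in~\eqref{xi} and $\beta$ large,
\begin{equation}\label{peierls}
\big|e^{\frac12\la\xi,Q_0\xi\ra}\big|\,\omega_0(\xi)\,e^{2[\xi]_0+|\xi|_0^{1/2}}\le e^{-\sqrt\beta\|m\|_1}\prod_{p:\,\xi'(p)\ne0}e^{\frac12(\re\xi'(p))^2+10|\xi'(p)|+1}.
\end{equation}
The terms which are quadratic in $\re\xi=\re\xi'$ are handled by $Q_0+N_0\le1$. Each plaquette lies in at most four $3$-cells. Applying $y^2/64\ge|y|-16$ on the support of $m$, we get
\begin{equation*}
\tfrac12\la\im\xi,Q_0\im\xi\ra=\tfrac1{64}\la\di\im\xi,\di\im\xi\ra\ge(2\pi\sqrt b-16)\|m\|_1-4\|\xi'\|_1.
\end{equation*}
Since $\ell_0=5$, we have $[\xi]_0\le\|\xi'\|_1+\frac{2\pi}5\sqrt b\,\|m\|_1$. By Lemma~\ref{l.primitive},
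\begin{equation*}
2|\xi|_0^{1/2}\le\sum_{p:\,\xi'(p)\ne0}\big(|\xi'(p)|+1\big)+Cb^{1/4}\|m\|_1.
\end{equation*}
The resulting coefficient of $\|m\|_1$ is $-\frac{4\pi}5\sqrt b+Cb^{1/4}+16\le-\sqrt\beta$, which proves~\eqref{peierls}.

\smallskip
\textit{Step 2.} Expand $\pi_Y$ according to the set of plaquettes which carry the measure $\nu$ and to the components of $m$. Let $K^\sharp(U)$ be the sum of the terms of $Z_{U,E}$ for which the blocks met by these objects form exactly the polymer $U$. The integrand factorizes over non-touching polymers, so $Z_{Y,E}=\Xi_Y(K^\sharp)$. By Lemma~\ref{l.primitive}, the forms $\xi$ occurring in $K^\sharp(U)$ are attached to $U$.

A plaquette meets at most four blocks, and a component $m$ at most $8\|m\|_1$. At most $C^l$ connected currents with $\|m\|_1=l$ meet a given block. Arguing as in~\eqref{reblock}, we deduce from~\eqref{peierls} that
\begin{equation*}
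\|K^\sharp\|_0^\sharp\le C\big(\|\nu\|+e^{-\sqrt\beta}\big)\le C|t|+o(1).
\end{equation*}
The spare factor $e^{|\xi|_0^{1/2}}$ in~\eqref{peierls} gives the Lipschitz bound in $E$, as in Proposition~\ref{p.int}. We define $K_0$ and $\en_0$ by applying Lemma~\ref{l.norm} to $K^\sharp$.

Finally, let $E=0$. The terms with $m\ne0$ or with at least two plaquettes have total norm at most $Ct^2+o(1)$. Up to the same error, Lemma~\ref{l.packet} lets us replace $\nu$ by $t\nu_*$ in the other terms. The term of a plaquette $p$ is then $-\frac t2z(p)^2$ plus a constant. Normalization removes the constants, again up to $Ct^2+o(1)$. The left side of~\eqref{sigma} for the resulting quadratic activity is $-\frac t2|h|^2$, which gives the last claim.
\end{proof}

\subsection{Construction of the homogenized coupling}
Given a source $u$ in $\Lambda$, put
\begin{equation*}
E_j:=\di\Gamma_ju^{\rm el}+i\,\delta\Gamma_ju^{\rm mag}.
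\end{equation*}
Define $K_0^u$ and $\en_0^u$ by Lemma~\ref{l.init} with $E=E_0$. As long as Proposition~\ref{p.step} applies, let $K^u_{j+1}:=\mathcal R_{E_{j+1}}K_j^u$ and $\en^u_{j+1}:=\en_{K_j^u,E_{j+1}}$. For every finite union $Y$ of $j$-blocks,
\begin{equation}\label{flow}
\int e^{\la\xi,z\ra}\prod_{i\le j}e^{\frac12\la\xi,Q_i\xi\ra+\la\xi,E_i\ra}\,\pi_Y(d\xi)=\exp\Big(\sum_{i\le j}\sum_{X\subseteq Y}\en_i^u(X)\Big)\,\Xi_Y(K_j^u)(z).
\end{equation}
Thus $K_j^u(X)$ is an alternating sum, over $Y\subseteq X$, of the left side divided by its value at $z=0$. We record three consequences of the construction.
\begin{itemize}
\item \emph{Locality.} By Lemmas~\ref{l.frd}(i) and~\ref{l.primitive}, $K_j^u(X)$ and $\en_j^u(X)$ depend only on the restrictions of $u$ and $\Lambda$ to the $4|X|\ell_j$-neighbourhood of $X$.
\item \emph{Symmetry.} The activity $K_j^0$ is real and even, because $\psi$ is real and even and $M_{-m}=-M_m$. It is symmetric when $\Lambda=\Z^4$. Indeed, a constant form is $\delta g$ with $g$ linear, so for constant $z$ the left side of~\eqref{flow} involves $M_m$ only through $m$.
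\item \emph{Continuity.} By~\eqref{peierls} and dominated convergence, each term in the series defining $\sigma_j(K_j^0)$ is continuous in $t$. The series converges uniformly, so $\sigma_j(K^0_j)$ is continuous on any interval where the flow is defined up to scale $j$.
\end{itemize}

\begin{proposition}\label{p.vacuum}
Let $L\ge L_0(\eta)$, $0<\ep\le c_L$ and $\ep_j:=\ep L^{-(1-\eta)j}$. If $\beta$ is large enough, depending on $L$, $\ep$ and $v$, there exists $t\in[-\ep,\ep]$ such that $\|K_j^0\|_j\le\ep_j$ for every $j$ and every $\Lambda$.
\end{proposition}

\begin{proof}
First let $\Lambda=\Z^4$, and write $\kappa_j:=\|K_j^0\|_j$ and $s_j:=\sigma_j(K_j^0)\in\R$. If $\kappa_j\le c_L$, then~\eqref{nonlin} and Proposition~\ref{p.contract}(ii) give $\|K^0_{j+1}-s_jH_{j+1}\|_{j+1}\le CL^{-1}\kappa_j$. With Lemma~\ref{l.init}, this yields an absolute constant $C_1\ge1$ such that
\begin{equation}\label{recursion}
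\kappa_0\le C_1|t|+o(1),\qquad\kappa_{j+1}\le C_1|s_j|+C_1L^{-1}\kappa_j,\qquad|s_{j+1}-4s_j|\le C_1L^{-1}\kappa_j.
\end{equation}
Assume $L^\eta\ge2C_1^2$ and set $a_j:=\ep_{j+1}/(2C_1)$, so that $C_1L^{-1}\ep_j\le a_j$. We construct nested compact intervals $J_j$ on which $\kappa_j\le\ep_j$, and whose image under $s_j$ is $[-a_j,a_j]$.

For $|t|\le a_0$ and $\beta$ large, we have $\kappa_0\le\ep$ and $|s_0+4t|\le a_0$. The intermediate value theorem provides $J_0\subseteq[-a_0,a_0]$. On $J_j$, the estimates~\eqref{recursion} give $\kappa_{j+1}\le\ep_{j+1}$ and $|s_{j+1}-4s_j|\le a_j$. So the image of $J_j$ under $s_{j+1}$ contains $[-3a_j,3a_j]$, and we can select $J_{j+1}\subseteq J_j$. We take $t\in\bigcap_jJ_j$.

For a finite cube, locality and Proposition~\ref{p.contract}(ii) give $\kappa^\Lambda_{j+1}\le C_1|s_j|+C_1L^{-1}\max(\kappa_j,\kappa_j^\Lambda)$, with the same numbers $s_j$. The bound $\kappa_j^\Lambda\le\ep_j$ follows by induction.
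\end{proof}

From now on we fix this value of $t$ and set $\bb:=b=(1+t)\beta$.

\section{Homogenization of the free energy}\label{s.source}

We now add the currents. Define $\alpha$ by $L^\alpha=2$, and let $\tau_j:=2^{-j}\ell_j^{-1}$. By Lemma~\ref{l.frd}(iii), a unit source on one cell produces a field $E_{j+1}\in C\tau_j\Sh_j$, of range at most $\ell_{j+1}$. An admissible source therefore produces a field in $Cc_0\ell_{j+1}^{1+\alpha}\tau_j\Sh_j\subseteq Cc_0L\,\Sh_j$. Likewise $E_0\in Cc_0\Sh_0$. If $c_0\le c_L$, then
\begin{equation}\label{fields}
E_0\in\tfrac12\Sh_0,\qquad E_{j+1}\in\tfrac12\Sh_j,\qquad\sum_{i\le j}E_i\in2\Sh_0 .
\end{equation}

\begin{proposition}\label{p.source}
One can choose $L$, and then $C_2$, $c_0$ and $c_L$, in terms of $\eta$ only, so that the following holds for $\ep\le c_L$ and all $j$ and $\Lambda$. If $u$ is admissible, then
\begin{equation}\label{ind1}
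\|K_j^u\|_j\le2\ep_j.
\end{equation}
If $u,u'$ are admissible and differ only at a cell $c$, then
\begin{equation}\label{ind2}
\|K_j^u-K_j^{u'}\|_j^+\le C_2\,\ep_j\tau_j|u(c)-u'(c)|,\qquad\|\en_j^u-\en_j^{u'}\|^+_j\le C_L\,\ell_j^{-2+\eta}|u(c)-u'(c)|.
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction on $j$, for all admissible sources at once. For $j=0$, the estimates~\eqref{ind2} are contained in Lemma~\ref{l.init}.

\smallskip
\textit{Step 1.} We deduce~\eqref{ind1} from~\eqref{ind2} at the same scale. Fix $X$. By locality, we may assume that $u$ is supported within distance $4|X|\ell_j$ of $X$, so that $\|u\|_1\le c_0(6|X|\ell_j)^{1+\alpha}\le Cc_0|X|^2/\tau_j$. Set the values of $u$ to zero one at a time. All the intermediate sources are admissible, and we obtain
\begin{equation*}
\|K_j^u(X)-K_j^0(X)\|_{j,X}\le CC_2c_0\,\ep_j|X|^2(2A)^{-|X|}\le\ep_jA^{-|X|},
\end{equation*}
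provided $c_0$ is small in terms of $C_2$. Proposition~\ref{p.vacuum} gives~\eqref{ind1}.

\smallskip
\textit{Step 2.} We pass to the next scale. By locality, Proposition~\ref{p.contract}(i) applies to $K_j^u-K_j^{u'}$. Combining it with~\eqref{nonlin} and~\eqref{ind1}, we get
\begin{equation*}
\|K_{j+1}^u-K_{j+1}^{u'}\|^+_{j+1}\le\big(CL^{-2}C_2+C_L\ep\,C_2+C_L\big)\,\ep_j\tau_j|u(c)-u'(c)|.
\end{equation*}
Since $\ep_{j+1}\tau_{j+1}=\frac12L^{-2+\eta}\ep_j\tau_j$, we need the bracket to be at most $\frac12L^{-2+\eta}C_2$. This holds if we take $L$ large, and then $\ep$ small and $C_2$ large in terms of $L$. The bound on $\en_{j+1}^u-\en_{j+1}^{u'}$ follows from~\eqref{enlip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We first identify the free energy as a sum over scales, and then distribute it along the source.

\smallskip
\textit{Step 1.} For a finitely supported admissible source, define
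\begin{equation}\label{Phi}
\Phi_\Lambda(u):=\sum_{j\ge0}\sum_X\big(\en_j^u(X)-\en_j^0(X)\big).
\end{equation}
Suppose that $u,u'$ differ only at $c$. By locality, at most $Cn^4(A/4)^n$ polymers with $n$ blocks see the difference. Hence~\eqref{ind2} gives
\begin{equation}\label{onecell}
\sum_{|X|=n}|\en_j^u(X)-\en_j^{u'}(X)|\le C_L\,2^{-n}\ell_j^{-2+\eta}|u(c)-u'(c)|.
\end{equation}
So~\eqref{Phi} converges absolutely and uniformly in $\Lambda$, and it is Lipschitz in $u$. Each term is eventually independent of $\Lambda$, and thus $\Phi_\Lambda(u)\to\Phi(u):=\Phi_{\Z^4}(u)$.

Let $\Lambda$ be finite, and take $Y\supseteq\Lambda$ and $z=0$ in~\eqref{flow}. We have $\sum_{1\le i\le j}Q_i\le N_0$, so~\eqref{fields} and~\eqref{peierls} allow us to send $j$ to infinity by dominated convergence. This shows that
\begin{equation}\label{ratio}
\mathcal Z_\Lambda(u)/\mathcal Z_\Lambda(0)=e^{\Phi_\Lambda(u)}.
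\end{equation}
Also $|\re E|\le1$ by~\eqref{fields}. Proposition~\ref{p.dual} and Lemma~\ref{l.frd} now give $W_\Lambda(\gamma,S)\to\exp(-\mathcal M_{\bb}(\gamma,S)+\Phi(u))$.

By~\eqref{ratio}, $\Phi_\Lambda(u)$ is the logarithm of $\mathcal Z_\Lambda(u)/\mathcal Z_\Lambda(0)$ obtained by continuity along the segment from $0$ to $u$. This description does not involve the blocks. It follows that $\Phi$ is invariant under all translations of $\Z^4$, and that it is real when $u^{\rm mag}=0$.

\smallskip
\textit{Step 2.} Order the cells lexicographically by base point and then by type, and put
\begin{equation*}
\phi_c(u):=\Phi(u\mathbf 1_{\le c})-\Phi(u\mathbf 1_{<c}).
\end{equation*}
This family is translation covariant, and its sum is $\Phi(u)$. The first bound in~\eqref{local} follows from~\eqref{onecell}. If $u=u'$ in $B_R(c)$, then by locality the terms with $10|X|\ell_j\le R$ are the same in $\phi_c(u)$ and $\phi_c(u')$. By~\eqref{onecell}, the others sum to at most
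\begin{equation*}
C_L|u(c)|\sum_j\ell_j^{-2+\eta}\,2^{-R/(10\ell_j)}\le C_L|u(c)|R^{-2+\eta}.
\end{equation*}
For an admissible source of infinite support, we set $\phi_c(u):=\lim_R\phi_c(u\mathbf 1_{B_R(c)})$, which preserves~\eqref{local}.

The proof of Theorem~\ref{t.coulomb} below uses only~\eqref{main} and~\eqref{local}, and it shows that $\bb$ is determined by the model. In particular, $\bb$ does not depend on $\eta$ or $\ep$. Since $|t|\le\ep$, and $\ep$ can be taken arbitrarily small for large $\beta$, we have $\bb/\beta\to1$.
\end{proof}

\section{Coulomb's law, continuum limit and duality}\label{s.cons}

On $\Z^4$, the operator $\Delta^{-1}$ acts on each component as the convolution with the lattice Green's function $G_4$. If $G_3$ denotes that of $\Z^3$, then $\sum_{k\in\Z}G_4(x,k)=G_3(x)$, and by~\cite[Theorem~4.3.1]{LL},
\begin{equation}\label{green}
G_4(x)=\frac1{4\pi^2|x|^2}+O(|x|^{-4}),\qquad G_3(x)=\frac1{4\pi|x|}+O(|x|^{-3}).
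\end{equation}
Both $W(\gamma)$ and $\mathcal M_{\bb}(\gamma,0)$ are invariant under the isometries of $\Z^4$. For electric sources, we may therefore average $\phi$ over the point group and assume that it is covariant under all these isometries. We write $\phi_e[\gamma]:=\phi_e(\bb^{-1/2}\gamma,0)$. On an infinite straight line of charge $q$, this density is a constant $\phi_q^{\rm line}$, and we define
\begin{equation*}
\mathfrak m_q:=\frac{q^2G_3(0)}{2\bb}-\phi_q^{\rm line}.
\end{equation*}

\begin{proof}[Proof of Theorem~\ref{t.coulomb}]
The loop $\gamma_{x,T}$ consists of four monotone paths, so its source is admissible. As $T\to\infty$,
\begin{equation*}
\la\gamma_{x,T},\Delta^{-1}\gamma_{x,T}\ra=2T\big(G_3(0)-G_3(x)\big)+o(T).
\end{equation*}
By~\eqref{local} and translation covariance, $T^{-1}\sum_e\phi_e[q\gamma_{x,T}]$ converges to the sum of the two densities of a pair of infinite lines. By~\eqref{local} again, each of them equals $\phi_q^{\rm line}+O(|x|^{-2+\eta})$. We conclude by~\eqref{main} and~\eqref{green}.
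\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.loops}(i) and~\ref{t.dual}]
Let $u_i$ be the source associated with the $i$-th path, and $u:=\sum_iu_i$. There is $\rho'>0$ such that, for $n$ large and $r\le\rho'n$, each $B_r(x)$ meets at most one path and carries a mass at most $c_0r$. For $r\ge\rho'n$ and $n$ large, the total mass is $O(n)$, which is less than $c_0r^{1+\alpha}$. So $u$ and the $u_i$ are admissible. By~\eqref{local},
\begin{equation*}
\Big|\sum_c\phi_c(u)-\sum_i\sum_c\phi_c(u_i)\Big|=O(n\cdot n^{-2+\eta}).
\end{equation*}
By~\eqref{main}, the logarithm of the ratio is, up to this error, minus the sum of the cross terms of $\mathcal M_{\bb}$. These are $\la\gamma_i^n,\Delta^{-1}\gamma_j^n\ra$, multiplied by $q_iq_j/\bb$ in the electric case and by $\bb g_ig_j$ in the magnetic case. The rescaled paths converge weakly as vector measures of bounded mass, and the limits have disjoint supports. Hence~\eqref{green} gives $\la\gamma_i^n,\Delta^{-1}\gamma_j^n\ra\to\mathcal G(\mathcal C_i,\mathcal C_j)$.
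\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.loops}(ii)]
The source is admissible for large $n$, as above. Let $e$ be an edge at distance $r$ from the nearest end of its side. In $B_{n/4}(e)$, the current coincides with an infinite path having a single corner. By~\eqref{local}, $\phi_e$ is within $O(n^{-2+\eta})$ of the density of that path, and the latter is $\phi_q^{\rm line}+O((1+r)^{-2+\eta})$. This last error is summable in $r$, and all oriented corners are equivalent under lattice isometries. Hence, for some constants $\mathfrak c_q'$,
\begin{equation*}
\sum_e\phi_e=\sum_s\big(n|s|\,\phi^{\rm line}_{q_s}+\mathfrak c'_{q_s}\big)+O(n^{-1+\eta}).
\end{equation*}
In the Maxwell energy, only parallel sides interact. Two distinct parallel sides are disjoint, and their interaction is $\mathcal G(s,s')+O(1/n)$ by~\eqref{green}. The interaction of a side of length $T$ with itself is
\begin{equation*}
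TG_3(0)-\sum_{k\in\Z}\min(|k|,T)\,G_4(0,k)=TG_3(0)-\frac{\log T}{2\pi^2}+\mathrm{const}+O(1/T).
\end{equation*}
Inserting these expansions in~\eqref{main} completes the proof.
\end{proof}

\appendix

\section{Decomposition of the plaquette weight}\label{app}

\begin{proof}[Proof of Lemma~\ref{l.packet}]
For $f$ analytic in a neighbourhood of the strip $|\im y|\le h$, let $\|f\|_{(h)}:=\sup_{|\im y|\le h}e^{h|y|}|f(y)|$. A shift of the contour shows that the Fourier transform is bounded from $\|\cdot\|_{(h+1)}$ to $\|\cdot\|_{(h)}$.

\smallskip
\textit{Step 1.} We write $w=\sum_kg(\cdot+2\pi k)$. For the Villain action, $g(\theta)=e^{-\beta\theta^2/2}$. Otherwise $g:=w\chi$, where $\chi$ is the convolution of $\mathbf 1_{[-\pi,\pi]}$ with the Gaussian density of variance $1/\beta$; the translates of $\chi$ by $2\pi\Z$ sum to $1$.

For real $\theta$, we have $g(\theta)\le e^{-a\beta\theta^2}$ with $a=a(v)>0$. This follows from the lower bound on $v$ if $|\theta|\le3\pi/2$, and from the decay of $\chi$ otherwise. For small real $s$, we also have $\re v(\theta+is)\ge v(\theta)-C(v)s^2$ and $|\chi(\theta+is)|\le e^{\beta s^2/2}\chi(\theta)$. Thus $G(y):=g(y/\sqrt\beta)$ has a Gaussian bound in every fixed strip, uniformly for large $\beta$. It converges locally uniformly to $e^{-y^2/2}$, and hence in every norm $\|\cdot\|_{(h)}$.

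The same is then true of $\widehat G(x):=(2\pi)^{-1/2}\int G(y)e^{-ixy}\,dy$. The Fourier coefficients of $w$ are proportional to $\widehat G(n/\sqrt\beta)$, so we set $\psi(z):=\widehat G(\sqrt{1+t}\,z)$. The function $r(z):=\psi(z)-e^{-z^2/2}$ is continuous in $t$ for the norm $\|\cdot\|_{(11)}$, and
\begin{equation}\label{rbound}
\big\|r+\tfrac t2z^2e^{-z^2/2}\big\|_{(11)}\le Ct^2+o(1).
\end{equation}

\smallskip
\textit{Step 2.} For any $r$ with $\|r\|_{(11)}<\infty$ and real $D,M$, let
\begin{equation*}
\tilde r(D,M):=\frac1{2\pi^{3/2}}\int_\R r(y)\,e^{-\frac12(y-D)^2-iMy}\,dy.
\end{equation*}
Shifting the contour to $\im y=\pm11$ gives $|\tilde r(D,M)|\le C\|r\|_{(11)}e^{-11|D|-11|M|}$. Fourier inversion in $M$, followed by $\int e^{-(z-D)^2}dD=\sqrt\pi$, gives
\begin{equation*}
r(z)=\iint e^{-\frac12(z-D)^2+iMz}\,\tilde r(D,M)\,dD\,dM=e^{-z^2/2}\int_{\mathbb C}e^{\xi z}\,\nu(d\xi),
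\end{equation*}
where $\xi=D+iM$ and $\nu(d\xi):=e^{-D^2/2}\tilde r(D,M)\,dD\,dM$. The map $r\mapsto\nu$ is linear, and $\|\nu\|\le C\|r\|_{(11)}$. We let $\nu_*$ be the image of $-\frac12z^2e^{-z^2/2}$, and conclude by~\eqref{rbound}.
\end{proof}

\end{document}
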